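\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Lip}{Lip}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
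\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Nonlinear Cotype of $L^1/H^1_0$]{Lipschitz Extension and Sharp Metric Cotype for $L^1/H^1_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain proved that the predual $\cX=L^1/H^1_0$ of $H^\infty$ has cotype $2$. We prove two nonlinear forms of this theorem.

First, $\cX$ has metric Markov cotype $2$. Thus, if $\cM$ is a metric space of Markov type $2$, every Lipschitz map $f$ from a subset of $\cM$ into $\cX$ has an extension $F\colon\cM\to\cX$ with
$$
\|F\|_{\Lip}\leq C\,M_2(\cM)\,\|f\|_{\Lip},
$$
where $C$ is an absolute constant. This solves Ball's extension problem for the target $\cX$.

Second, $\cX$ satisfies the Mendel--Naor metric cotype $2$ inequality on $\bbZ_m^n$ at the optimal scale $m\asymp\sqrt n$. In particular, neither $c_0$ nor any $\ell^q$, $q>2$, embeds coarsely or uniformly into $\cX$.

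Both results extend to the duals of the disc algebra and of $H^\infty$. They follow from a nonlinear martingale inequality, which we prove by constructing bounded $H^\infty$-valued martingales with prescribed mean increments.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper contains two results on the metric geometry of the space $\cX=L^1/H^1_0$. The first concerns metric Markov cotype \cite{Ba92}, \cite{MN13}, \cite{MN14}. Let $n,t\in\bbN$, let $A=(a_{ij})$ be a stochastic $n\times n$ matrix which is reversible with respect to a probability vector $(\pi_i)$, and let $x_1,\dots,x_n\in\cX$. We show in Theorem \ref{t5.1} that there are $z_1,\dots,z_n\in\cX$ such that
\begin{equation}\label{1.1}
\sum_i\pi_i\|x_i-z_i\|^2+t\sum_{i,j}\pi_ia_{ij}\|z_i-z_j\|^2
\leq \frac{C}{t}\sum_{s=1}^t\sum_{i,j}\pi_i(A^s)_{ij}\|x_i-x_j\|^2,
\end{equation}
with $C$ absolute. By definition, this says that $\cX$ has metric Markov cotype $2$. It follows that every Lipschitz map into $\cX$ from a subset of a Hilbert space, or of $L^p$ with $2\leq p<\infty$, has a Lipschitz extension to the whole space (Corollary \ref{c5.3}).

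The linear prototype is Maurey's theorem \cite{Ma74}: operators from subspaces of a space of type $2$ into a space of cotype $2$ extend. Ball \cite{Ba92} proved a Lipschitz version for targets whose modulus of convexity has power type $2$, and asked about the target $\ell^1$. Cotype $2$ alone is not sufficient, since the Lipschitz statement fails for a subspace of $\ell^1$ (cf.\ \cite{Ka12}, \cite[Sect.~1.6]{MN13}). The case of $\ell^1$ itself was settled recently in \cite{OA26}, and a proof for $L^1$ by Mendel and Naor is announced in \cite{Na26}.

The second result concerns metric cotype in the sense of \cite{MN08}. We show in Theorem \ref{t5.4} that for $n\in\bbN$, $m\in4\bbN$, and every $f\colon\bbZ_m^n\to\cX$,
\begin{equation}\label{1.2}
\sum_{k=1}^n\bbE_u\big\|f\big(u+\tfrac m2e_k\big)-f(u)\big\|^2
\leq C\big(n+m^2\big)\,\bbE_{u,\varepsilon}\|f(u+\varepsilon)-f(u)\|^2,
\end{equation}
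where $u\in\bbZ_m^n$ and $\varepsilon\in\{-1,0,1\}^n$ are independent and uniformly distributed. For $m\geq\sqrt n$ this is the metric cotype $2$ inequality, and no smaller order of $m$ is possible \cite[Lemma~2.3]{MN08}.

The size of $m$ is what matters for coarse and uniform embeddings. Mendel and Naor obtained the optimal size for spaces of nontrivial type \cite[Theorem~4.1]{MN08} and asked whether this assumption can be dropped. In general it cannot, since there is a coarsely universal space of finite cotype \cite{Un26}. The optimal size was obtained for $L^1$ by Cheng, Wang, and Xiang \cite{CWX26} (see also \cite{Wa26}), and for the trace class by Jiao, Luo, and Wu \cite{JLW26}.

The space $\cX$ has cotype $2$ by Bourgain's theorem \cite{Bo84}, but none of these positive results applies to it. It contains $\ell^1$ and so has trivial type. It also fails the analytic Radon--Nikodym property, and therefore does not embed linearly into any commutative or noncommutative $L^1$-space (cf.\ \cite{HP89}). As far as we know, \eqref{1.1} was not known for $\cX$ with any exponent in place of $2$, and the best available scale in the metric cotype $2$ inequality was $m\asymp n^{3/2}$, which follows from \cite{Bo84} and \cite{GMN11}.

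Both \eqref{1.1} and \eqref{1.2} are deduced from Theorem \ref{t4.2}, a nonlinear substitute for Pisier's martingale inequality \cite{Pi75}. Deductions of this kind were made for barycentric metric spaces in \cite{MN13} and \cite{EMN19}, and Section \ref{s5} follows those papers. The new part is the martingale inequality. In Section \ref{s4} we reduce it by duality to an estimate for $H^\infty$-valued increments along a Markov chain which, after centering, are martingale differences in both time directions. That estimate is proved in Section \ref{s3}. One would like to stop the forward martingale at those points of the circle where it becomes large, but this destroys analyticity. We damp it instead at an analytic rate, and restore the lost mass at the next step. The backward martingale bounds the mean rate at every state of the chain. The tools for this construction are prepared in Section \ref{s2}.

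We use the following notation. The spaces $L^p$ and $H^p$ refer to the unit circle $\bbT$ with normalized Lebesgue measure $\sigma$, and $H^1_0=\{h\in H^1\,|\,h(0)=0\}$. We identify $\cX^*$ with $H^\infty$ and use the real pairing
\[
\langle h,g+H^1_0\rangle=\Re\int_\bbT hg\,d\sigma,\quad h\in H^\infty,\ g\in L^1.
\]
The norms of $\cX$ and $H^\infty$ are both written $\|\cdot\|$. Pointwise relations on $\bbT$ hold almost everywhere. Empty sums and maxima over the empty set are zero.

\section{Analytic Majorants and Pathwise Bounds for Martingales}\label{s2}

This section provides three lemmas. The first contains all the complex analysis needed for the martingale inequality. It is a variant of the majorization arguments developed by Kislyakov in connection with Bourgain's theorem (cf.\ \cite{GK01}, \cite{Ki99}), and we prove it in the form in which it will be used.

\begin{lemma}\label{l2.1}
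Let $\Omega$ be a finite probability space whose points have positive mass. Suppose that $g_\omega\in L^\infty$, $g_\omega\geq1$, $\omega\in\Omega$, and that $\bbE\,g_\omega^8\leq\kappa^8$ on $\bbT$ for some $\kappa>0$. Then there are $b_\omega\in H^\infty$ such that
\begin{equation}\label{2.1}
\Re b_\omega\geq g_\omega,\quad |\Im b_\omega|\leq\Re b_\omega,\quad\omega\in\Omega,
\end{equation}
and $\bbE\Re b_\omega\leq2\kappa$ on $\bbT$.
\end{lemma}

\begin{proof}
For a positive $h\in L^2$ with conjugate function $\widetilde h$, put $F[h]=h+i\widetilde h\in H^2$. This function has positive real part in the unit disc $\bbD$, and it satisfies $|F[h]|\geq h$ and $\|F[h]\|_2^2\leq2\|h\|_2^2$.

Let $\varrho\in L^1$, $\varrho\geq0$, $\int\varrho\,d\sigma=1$. Using principal branches, define
\[
O=F\big[(1+\varrho)^{1/2}\big],\quad F_\omega=F\big[|O|g_\omega^4\big],\quad
b^\varrho_\omega=\sqrt2\,F_\omega^{1/4}O^{-1/4}.
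\]
Then $|\arg b^\varrho_\omega|\leq\pi/4$ in $\bbD$ and $|b^\varrho_\omega|\geq\sqrt2\,g_\omega$ on $\bbT$, so \eqref{2.1} holds. Since $1+\varrho\leq|O|^2$ and $\|O\|_2^2\leq4$,
\begin{equation}\label{2.2}
\int(1+\varrho)\,\bbE|b^\varrho_\omega|^8\,d\sigma\leq16\,\bbE\|F_\omega\|_2^2
\leq32\int|O|^2\,\bbE g_\omega^8\,d\sigma\leq(2\kappa)^8.
\end{equation}
An analytic function with positive real part lies in $H^{1/2}$, so $b^\varrho_\omega\in H^8$ by Smirnov's theorem. By \eqref{2.2} and H\"older's inequality,
\begin{equation}\label{2.3}
\int\varrho\,\bbE\Re b^\varrho_\omega\,d\sigma\leq2\kappa.
\end{equation}

Let $\cK$ be the set of families $(b_\omega)$ in $H^8$ which satisfy \eqref{2.1} and $\bbE\|b_\omega\|_8^8\leq(2\kappa)^8$. It is convex and weakly compact, and it contains every family $(b^\varrho_\omega)$. Suppose that no member of $\cK$ satisfies $\bbE\Re b_\omega\leq2\kappa$. Then the Hahn--Banach theorem gives a real $\varrho\in L^{8/7}$ with
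\[
\sup\bigg\{\int\varrho h\,d\sigma\,\bigg|\,h\in L^8,\ h\leq2\kappa\bigg\}
<\min_{\cK}\int\varrho\,\bbE\Re b_\omega\,d\sigma .
\]
This forces $\varrho\geq0$ and $\varrho\neq0$. After normalizing $\varrho$, one obtains a contradiction to \eqref{2.3}. Hence some member of $\cK$ has $\bbE\Re b_\omega\leq2\kappa$. Its components are bounded on $\bbT$, because each $\omega$ has positive mass, and so they lie in $H^\infty$.
\end{proof}

The next lemma is deterministic and is in the spirit of the Garsia--Rodemich--Rumsey inequality \cite{GRR70}. Consider a finite sequence of pairs $(u_l,\gamma_l)\in\bbC\times[0,\infty)$, $l=1,2,\dots$, with
\begin{equation}\label{2.4}
|u_l|^2\leq\min\{1,\gamma_l\}.
\end{equation}
For $0\leq j\leq k$ put $S_{j,k}=\sum_{j<l\leq k}u_l$ and $\tau_{j,k}=\sum_{j<l\leq k}\gamma_l$, and define
\begin{equation}\label{2.5}
\Gamma_k=\max\big\{|S_{j,k}|^6\,\tau_{j,k}^{-2}\,\big|\,0\leq j<k,\ 0<\tau_{j,k}\leq1\big\}.
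\end{equation}
Note that $\Gamma_k$ depends only on the first $k$ pairs.

\begin{lemma}\label{l2.2}
Assume \eqref{2.4}. Then for $0\leq j\leq k$,
\begin{equation}\label{2.6}
|S_{j,k}|\leq21\bigg(1+\sum_{j<l\leq k}\gamma_l(1+\Gamma_{l-1})\bigg).
\end{equation}
\end{lemma}

\begin{proof}
Put $h_l=\gamma_l(1+\Gamma_{l-1})$. We first show, by induction on $k-j$, that
\begin{equation}\label{2.7}
\sum_{j<l\leq k}h_l\leq1\quad\text{implies}\quad|S_{j,k}|\leq20\,\tau_{j,k}^{1/6}\leq 20.
\end{equation}
Here $\tau:=\tau_{j,k}\leq1$. If $\tau=0$, then $S_{j,k}=0$ by \eqref{2.4}. Otherwise, let $I$ be the set of $l\in\{j+1,\dots,k\}$ with $\tau_{l,k}\leq\tau/2$. It has the form $\{l_0,\dots,k\}$, and $\sum_{l\in I}\gamma_l=\tau_{l_0-1,k}>\tau/2$. Hence $\Gamma_{l-1}\leq2/\tau$ for some $l\in I$. For this $l$,
\[
|S_{j,l-1}|^6\leq\Gamma_{l-1}\tau^2\leq2\tau,\quad|u_l|\leq\tau^{1/6},\quad
|S_{l,k}|\leq20(\tau/2)^{1/6},
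\]
the last bound being the induction hypothesis. Since $2^{1/6}+1+20\cdot2^{-1/6}<20$, this proves \eqref{2.7}.

In general, divide $\{j+1,\dots,k\}$ from left to right into blocks, closing a block as soon as the sum of $h_l$ over it exceeds $1$. There are at most $\sum_{j<l\leq k}h_l$ closed blocks. Each contributes at most $20+1$ to $|S_{j,k}|$, by \eqref{2.7} and \eqref{2.4}. The remaining indices contribute at most $20$.
\end{proof}

The last lemma will be applied to a path read backwards. Its proof uses the self-normalized exponential supermartingale of \cite{BT08}.

\begin{lemma}\label{l2.3}
There is an absolute constant $\kappa$ with the following property. Let $(u_l)$ be a finite, bounded, complex martingale difference sequence for a filtration $(\cF_l)$, and let $(\gamma_l)$ be an adapted sequence with
\begin{equation}\label{2.8}
\gamma_l\geq|u_l|^2+\bbE\big[|u_l|^2\,\big|\,\cF_{l-1}\big].
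\end{equation}
Put $M_j=\sum_{l\leq j}u_l$, $\tau_j=\sum_{l\leq j}\gamma_l$, and $G=\max\{|M_j|^6\tau_j^{-2}\,|\,0<\tau_j\leq1\}$. Then $\bbE(1+G)^8\leq\kappa^8$.
\end{lemma}

\begin{proof}
For all real $t$ one has $e^{t-t^2/2}\leq1+t+t^2/2$. Apply this with $t=\lambda\Re(\eta u_l)$, where $\lambda>0$ and $|\eta|=1$. By \eqref{2.8}, it follows that $\exp(\lambda\Re(\eta M_j)-\lambda^2\tau_j/2)$ is a supermartingale starting at $1$.

Let $M^*_\delta=\max\{|M_j|\,|\,\tau_j\leq\delta\}$. The maximal inequality for positive supermartingales, with $\eta\in\{\pm1,\pm i\}$ and $\lambda=t/(\sqrt2\,\delta)$, gives
\[
\bbP(M^*_\delta\geq t)\leq4e^{-t^2/(4\delta)},\quad t,\delta>0.
\]
Thus $\|(M^*_\delta)^6\|_{L^8(\bbP)}\leq C\delta^3$ with $C$ absolute. Since $G\leq\sum_{s\geq0}4^{s+1}(M^*_{2^{-s}})^6$, one concludes that $\|G\|_{L^8(\bbP)}\leq8C$.
\end{proof}

\section{Bounded Analytic Martingales with Prescribed Mean Increments}\label{s3}

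In this section we prove Theorem \ref{t3.3}, the central estimate of the paper. We work with time-dependent Markov chains, regarding time as part of the state.

\begin{hypothesis}\label{h3.1}
Let $N\in\bbN$, let $V$ be the disjoint union of finite nonempty sets $V_0,\dots,V_N$, and put $V'=V\setminus V_N$. Let $p\colon V\times V\to[0,1]$ vanish outside $\bigcup_{k<N}V_k\times V_{k+1}$ and satisfy $\sum_wp(v,w)=1$ for $v\in V'$. Let $x\colon V_N\to\cX$ be any map.
\end{hypothesis}

We write $(Z_k)$ for the Markov chain with transition probabilities $p$. For $v\in V_k$, the symbol $\bbE_v$ denotes expectation for the chain started at $Z_k=v$. Set
\begin{equation}\label{3.1}
\xi=x(Z_N),\quad c(v)=\bbE_v\xi,\quad r(v)=\inf_{z\in\cX}\bbE_v\|\xi-z\|,\quad v\in V.
\end{equation}

Given a probability vector $\nu$ on $V'$, extended by zero to $V$, we start the chain at a state distributed according to $\nu$. The starting time is thus random. The probabilities of visiting a state $w$, and of making the step from $v$ to $w$, are
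\begin{equation}\label{3.2}
\pi(w)=\nu(w)+\sum_{v\in V}\pi(v)p(v,w),\quad\pi(v,w)=\pi(v)p(v,w).
\end{equation}
It is convenient to add a symbol $*$ from which the chain enters. We put $V_*=V\cup\{*\}$ and $\pi(*,w)=\nu(w)$, so that $\pi(w)=\sum_{v\in V_*}\pi(v,w)$.

\begin{hypothesis}\label{h3.2}
In addition to Hypothesis \ref{h3.1}, let $\nu$ be a probability vector on $V'$, and let $d\colon V_*\times V\to H^\infty$ satisfy $\|d(v,w)\|\leq1/2$ and
\begin{equation}\label{3.3}
\sum_{v\in V_*}\pi(v,w)d(v,w)=\sum_{u\in V}\pi(w,u)d(w,u),\quad w\in V'.
\end{equation}
\end{hypothesis}

\begin{theorem}\label{t3.3}
Assume Hypothesis \ref{h3.2}. Then, with an absolute constant $L$,
\begin{equation}\label{3.4}
\begin{split}
&\sum_{v,w\in V}\pi(v,w)\langle d(v,w),c(w)-c(v)\rangle\\
&\quad\leq L\sum_{v\in V}\nu(v)r(v)+L\sum_{v,w\in V}\pi(v,w)\big(r(v)+r(w)\big)\|d(v,w)\|^2.
\end{split}
\end{equation}
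\end{theorem}

\begin{proof}
States with $\pi(w)=0$ play no role and are discarded. There are five steps.

\smallskip\noindent
\textbf{Step 1. The two centerings.} Define
\begin{gather*}
\mu(w)=\frac1{\pi(w)}\sum_{v\in V_*}\pi(v,w)d(v,w),\\
d^-(v,w)=d(v,w)-\mu(w),\quad d^+(v,w)=d(v,w)-\mu(v),
\end{gather*}
where $v\in V_*$ for $d^-$ and $v\in V$ for $d^+$. Then $\|\mu(w)\|\leq1/2$ and $\|d^\pm(v,w)\|\leq1$. The definition of $\mu$ and \eqref{3.3} give, respectively,
\begin{equation}\label{3.5}
\sum_{v\in V_*}\pi(v,w)d^-(v,w)=0,\ \ w\in V,\qquad
\sum_{w\in V}p(v,w)d^+(v,w)=0,\ \ v\in V'.
\end{equation}
We also introduce the nonnegative numbers
\begin{equation}\label{3.6}
s(w)=\frac1{\pi(w)}\sum_{v\in V_*}\pi(v,w)\|d^-(v,w)\|^2,\quad
\gamma(v,w)=\|d^-(v,w)\|^2+s(w).
\end{equation}

\smallskip\noindent
\textbf{Step 2. The damping rates.} A \emph{history} is a sequence $\omega=(v_a,\dots,v_k)$, $a\leq k$, $v_l\in V_l$, whose weight
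\[
q(\omega)=\nu(v_a)\prod_{a<l\leq k}p(v_{l-1},v_l)
\]
is positive. Let $\Omega_v$ be the set of histories ending at $v$. Their weights add up to $\pi(v)$, and we write $\bbE^v$ for the average over $\Omega_v$ with respect to $q/\pi(v)$.

For $\omega$ as above and $\zeta\in\bbT$, the pairs
\[
\big(d^-(v_{l-1},v_l)(\zeta),\,\gamma(v_{l-1},v_l)\big),\quad a<l\leq k,
\]
satisfy \eqref{2.4}. Let $\Gamma_\omega(\zeta)$ be the quantity \eqref{2.5} at the last index of this sequence. Then $\Gamma_\omega\in L^\infty$.

A random history in $\Omega_v$, read from its end, is a Markov chain. It moves from $w$ to $u\in V_*$ with probability $\pi(u,w)/\pi(w)$ and stops at $*$. By \eqref{3.5}, the values of $d^-(\cdot,\cdot)(\zeta)$ along this chain, including the step to $*$ and continued by zeros, are martingale differences. By \eqref{3.6}, the corresponding values of $\gamma$ satisfy \eqref{2.8}. The sums occurring in $\Gamma_\omega(\zeta)$ are initial sums of this reversed sequence. Hence Lemma \ref{l2.3} gives $\bbE^v(1+\Gamma_\omega)^8\leq\kappa^8$ on $\bbT$.

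Now apply Lemma \ref{l2.1} on each $\Omega_v$, and put $K=6\kappa$. One obtains $b_\omega\in H^\infty$ such that
\begin{equation}\label{3.7}
\Re b_\omega\geq1+\Gamma_\omega,\quad|\Im b_\omega|\leq\Re b_\omega,\quad
\bbE^v|b_\omega|\leq K/2.
\end{equation}
We set $B_\omega=b_\omega+K$.

\smallskip\noindent
\textbf{Step 3. The multipliers.} We define $\Phi_\omega\in H^\infty$ by induction on the final time of $\omega$. If $\omega$ consists of one state, let $\Phi_\omega=1$. If $\omega\in\Omega_v$ is extended by a step to $w$, let
\begin{equation}\label{3.8}
\Phi_{\omega w}=\Phi_\omega e^{-\gamma(v,w)B_\omega}+\iota(v,w),\quad
\iota(v,w)=1-\bbE^v\big[\Phi_\omega e^{-\gamma(v,w)B_\omega}\big].
\end{equation}
We claim that
\begin{equation}\label{3.9}
\bbE^v\Phi_\omega=1,\quad\|\Phi_\omega\|\leq2,\quad\|\iota(v,w)\|\leq2K\gamma(v,w).
\end{equation}
By construction, $\Phi$ has mean $1$ over the histories with a given last step, and this proves the first assertion.

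For the other two, assume $\|\Phi_\omega\|\leq2$ on $\Omega_v$, and abbreviate $\gamma=\gamma(v,w)$. Then
\[
\iota(v,w)=1-e^{-K\gamma}+e^{-K\gamma}\,\bbE^v\big[\Phi_\omega\big(1-e^{-\gamma b_\omega}\big)\big].
\]
Since $|1-e^{-z}|\leq|z|$ for $\Re z\geq0$, one infers from \eqref{3.7} that
\[
|\iota(v,w)|\leq1-e^{-K\gamma}+K\gamma e^{-K\gamma}\leq2\big(1-e^{-K\gamma}\big)\leq2K\gamma.
\]
Therefore $|\Phi_{\omega w}|\leq2e^{-K\gamma}+2(1-e^{-K\gamma})=2$, which completes the induction.

\smallskip\noindent
\textbf{Step 4. A bound valid on every path.} Fix a history $(v_a,\dots,v_N)$. Write $\omega_k=(v_a,\dots,v_k)$, and let $d^\pm_l$, $\gamma_l$, $\iota_l$ be the values of $d^\pm$, $\gamma$, $\iota$ at $(v_{l-1},v_l)$. Put $\iota_a=1$, and for $a\leq j\leq k\leq N$ define
\[
\phi_{j,k}=\exp\bigg(-\sum_{j<l\leq k}\gamma_lB_{\omega_{l-1}}\bigg),\quad
W_j=\sum_{k=j}^{N-1}\phi_{j,k}\,d^+_{k+1}.
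\]
Iterating \eqref{3.8} gives $\Phi_{\omega_k}=\sum_{j=a}^k\iota_j\phi_{j,k}$, and hence
\begin{equation}\label{3.10}
\sum_{k=a}^{N-1}\Phi_{\omega_k}d^+_{k+1}=\sum_{j=a}^{N-1}\iota_jW_j.
\end{equation}
We will show that
\begin{equation}\label{3.11}
\|W_j\|\leq88.
\end{equation}

Fix $j$ and a point of $\bbT$. Put
\[
T_k=\sum_{j<l\leq k}d^+_l,\quad \Lambda_k=\sum_{j<l\leq k}\gamma_l\Re B_{\omega_{l-1}},
\]
so that $|\phi_{j,k}|=e^{-\Lambda_k}$. Since $T_k=\sum_{j<l\leq k}d^-_l+\mu(v_k)-\mu(v_j)$, Lemma \ref{l2.2} and \eqref{3.7} give $|T_k|\leq22(1+\Lambda_k)$. For $k>j$ this also yields
\[
|T_k|\leq|T_{k-1}|+1\leq23(1+\Lambda_{k-1}).
\]
If $|\Im z|\leq\Re z$, then $|1-e^{-z}|\leq|z|\int_0^1e^{-t\Re z}\,dt\leq\sqrt2\,(1-e^{-\Re z})$. Thus
\[
|\phi_{j,k-1}-\phi_{j,k}|\leq\sqrt2\int_{\Lambda_{k-1}}^{\Lambda_k}e^{-t}\,dt.
\]
Summation by parts now gives
\begin{align*}
|W_j|&\leq|\phi_{j,N}T_N|+\sum_{k=j+1}^N|\phi_{j,k-1}-\phi_{j,k}|\,|T_k|\\
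&\leq22+23\sqrt2\int_0^\infty(1+t)e^{-t}\,dt<88.
\end{align*}

\smallskip\noindent
\textbf{Step 5. Conclusion.} Let $D$ denote the left-hand side of \eqref{3.4}. Since $c(v)$ and $\mu(v)$ are the $p(v,\cdot)$-averages of $c(\cdot)$ and $d(v,\cdot)$, and since $\bbE^v\Phi_\omega=1$,
\begin{align*}
D&=\sum_{v,w\in V}\pi(v,w)\langle d^+(v,w),c(w)\rangle\\
&=\sum_{v,w\in V}\ \sum_{\omega\in\Omega_v}q(\omega)p(v,w)\langle\Phi_\omega d^+(v,w),c(w)\rangle.
\end{align*}
Let $\bbE$ refer to the whole trajectory of the chain started according to $\nu$. The Markov property and \eqref{3.10} show that $D=\bbE\sum_{j=a}^{N-1}\langle\iota_jW_j,\xi\rangle$.

Now $\phi_{j,k}$ is determined by $\omega_k$, and $\iota_j$ by $\omega_j$. By the second identity in \eqref{3.5}, $\iota_jW_j$ therefore has conditional mean zero given $\omega_j$. Conditionally on $\omega_j$, one may thus replace $\xi$ by $\xi-z$ for any $z\in\cX$. By \eqref{3.11} and \eqref{3.9},
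\begin{equation}\label{3.12}
D\leq88\,\bbE\sum_{j=a}^{N-1}\|\iota_j\|\,r(v_j)
\leq88\sum_{v\in V}\nu(v)r(v)+176K\sum_{v,w\in V}\pi(v,w)\gamma(v,w)r(w).
\end{equation}
Only $w\in V'$ contribute to the last sum, since $r=0$ on $V_N$. For such $w$, \eqref{3.3} implies $\pi(w)\|\mu(w)\|^2\leq\sum_u\pi(w,u)\|d(w,u)\|^2$, and so
\begin{align*}
\sum_{v\in V}\pi(v,w)\gamma(v,w)&\leq2\pi(w)s(w)\\
&\leq\nu(w)+4\sum_{v\in V}\pi(v,w)\|d(v,w)\|^2+4\sum_{u\in V}\pi(w,u)\|d(w,u)\|^2.
\end{align*}
Inserting this into \eqref{3.12} proves \eqref{3.4} with $L=88(1+8K)$.
\end{proof}

\begin{remark}\label{r3.4}
Damping by the exponential of an accumulated analytic function with positive real part is the device used by Jones \cite{Jo83} to solve $\overline\partial$-equations with bounds. Here it is combined with the correction $\iota(v,w)$, which keeps the mean of the multiplier exactly equal to $1$ at every state. \hfill$\diamond$
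\end{remark}

\section{A Nonlinear Martingale Inequality in $L^1/H^1_0$}\label{s4}

Our goal in this section is Theorem \ref{t4.2}. We first pass from Theorem \ref{t3.3} to its predual form. Assuming Hypothesis \ref{h3.1}, define for $v,w\in V$ and $z\in\cX$,
\begin{equation}\label{4.1}
\Psi_{v,w}(z)=\max\big\{\langle h,z\rangle-L\big(r(v)+r(w)\big)\|h\|^2\,\big|\,h\in H^\infty,\ \|h\|\leq1/2\big\}.
\end{equation}
This function is convex, nonnegative, and $(1/2)$-Lipschitz, and it vanishes at $0$. Put $\rho=L(r(v)+r(w))$. Taking for $h$ a norming functional of $z$, multiplied by $\|z\|/(2\rho+2\|z\|)$, one obtains
\begin{equation}\label{4.2}
\|z\|^2\leq4\big[L\big(r(v)+r(w)\big)+\|z\|\big]\Psi_{v,w}(z).
\end{equation}
For an extension $y\colon V\to\cX$ of $x$ and for $v\in V_k$, set
\[
J_v(y)=\frac12\|y(v)-c(v)\|+\bbE_v\sum_{k<l\leq N}\Psi_{Z_{l-1},Z_l}\big(y(Z_l)-y(Z_{l-1})\big).
\]

\begin{proposition}\label{p4.1}
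Assume Hypothesis \ref{h3.1}. Then $x$ has an extension $y\colon V\to\cX$ such that $J_v(y)\leq(L+1)r(v)$ for all $v\in V$.
\end{proposition}

\begin{proof}
Let $\varepsilon>0$. We first find an extension $y$ with
\begin{equation}\label{4.3}
J_v(y)<Lr(v)+\varepsilon,\quad v\in V'.
\end{equation}
Suppose there is none. The functions $J_v$ are convex, so separation in $\bbR^{V'}$ gives a probability vector $\nu$ on $V'$ such that
\[
\sum_v\nu(v)J_v(y)\geq L\sum_v\nu(v)r(v)+\varepsilon\quad\text{for every extension }y.
\]
With $\pi$ as in \eqref{3.2}, the left-hand side equals $\max_d\cL(y,d)$. Here $d$ ranges over all maps $V_*\times V\to H^\infty$ with $\|d(v,w)\|\leq1/2$, and
\begin{align*}
\cL(y,d)&=\sum_{v\in V'}\nu(v)\langle d(*,v),y(v)-c(v)\rangle\\
&\quad+\sum_{v,w\in V}\pi(v,w)\Big[\langle d(v,w),y(w)-y(v)\rangle-L\big(r(v)+r(w)\big)\|d(v,w)\|^2\Big].
\end{align*}
The admissible maps $d$ form a weak$^*$ compact convex set. The function $\cL$ is affine in $y$, and it is concave and weak$^*$ upper semicontinuous in $d$. By the minimax theorem \cite{Fa53}, there is a single $d$ such that
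\begin{equation}\label{4.4}
\cL(y,d)\geq L\sum_v\nu(v)r(v)+\varepsilon\quad\text{for every extension }y.
\end{equation}
An affine function which is bounded below is constant. Hence the coefficient of $y(w)$ in $\cL(y,d)$ vanishes for each $w\in V'$, which is precisely \eqref{3.3}. But then \eqref{4.4} with $y=c$ contradicts Theorem \ref{t3.3}. This proves \eqref{4.3}.

Now replace $y(v)$ by $c(v)$ at every state with $r(v)=0$. By \eqref{4.3}, each value moves by at most $2\varepsilon$. If $r(v)=0$, then $\xi$ is almost surely constant for the chain started at $v$, so the new extension has $J_v=0$. Every other $J_v$ increases by at most $2N\varepsilon$. It remains to choose $(2N+1)\varepsilon$ smaller than all positive values of $r$.
\end{proof}

\begin{theorem}\label{t4.2}
There is an absolute constant $C_0$ with the following property. Assume Hypothesis \ref{h3.1}. Then $x$ has an extension $y\colon V\to\cX$ such that for all $0\leq k\leq N$, $v\in V_k$, and $z\in\cX$,
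\begin{equation}\label{4.5}
\|y(v)-z\|^2+\bbE_v\sum_{k<l\leq N}\|y(Z_l)-y(Z_{l-1})\|^2\leq C_0\,\bbE_v\|x(Z_N)-z\|^2.
\end{equation}
\end{theorem}

\begin{proof}
We take $y$ from Proposition \ref{p4.1} and argue as in Garsia's lemma on increasing processes \cite{Ga73}. Fix $v$ and $z$. After relabeling the times we may assume $k=0$. Let $(\cF_l)$ be the filtration of the chain started at $v$, and put
\[
R_l=\max_{0\leq j\leq l}\bbE_v\big[\|\xi-z\|\,\big|\,\cF_j\big],\quad
\Delta_l=y(Z_l)-y(Z_{l-1}),\quad\psi_l=\Psi_{Z_{l-1},Z_l}(\Delta_l),
\]
with $R_{-1}=0$ and $\psi_0=0$. Both $r(Z_l)$ and $\|c(Z_l)-z\|$ are at most $R_l$. Hence Proposition \ref{p4.1} gives
\begin{equation}\label{4.6}
\|y(Z_l)-z\|\leq(2L+3)R_l,\quad2\psi_l\leq\|\Delta_l\|\leq2(2L+3)R_l.
\end{equation}
By \eqref{4.2}, it follows that $\|\Delta_l\|^2\leq24(L+1)R_l\psi_l$. Using Proposition \ref{p4.1} once more,
\[
\bbE_v\bigg[\sum_{l\geq j}\psi_l\,\bigg|\,\cF_j\bigg]\leq\psi_j+(L+1)r(Z_j)\leq(3L+4)R_j.
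\]
Since $(R_j)$ is adapted and nondecreasing,
\[
\bbE_v\sum_lR_l\psi_l=\bbE_v\sum_{j=0}^N(R_j-R_{j-1})\sum_{l\geq j}\psi_l\leq(3L+4)\,\bbE_vR_N^2.
\]
Doob's inequality gives $\bbE_vR_N^2\leq4\,\bbE_v\|\xi-z\|^2$. Together with the first bound in \eqref{4.6} for $l=0$, this proves \eqref{4.5} with $C_0=(2L+3)^2+96(L+1)(3L+4)$.
\end{proof}

\begin{remark}\label{r4.3}
For the linear extension $y=c$, inequality \eqref{4.5} is martingale cotype $2$. This implies superreflexivity \cite{Pi75} and so fails in $\cX$. The applications below depend on the fact that $y$ is a function of the current state alone, and not of the path leading to it. \hfill$\diamond$
\end{remark}

\section{Metric Markov Cotype, Lipschitz Extension, and Metric Cotype}\label{s5}

We now deduce the results stated in the introduction, starting with \eqref{1.1}.

\begin{theorem}\label{t5.1}
The space $L^1/H^1_0$ has metric Markov cotype $2$. More precisely, \eqref{1.1} holds with $C=17C_0$.
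\end{theorem}

\begin{proof}
Put $D_s=\sum_{i,j}\pi_i(A^s)_{ij}\|x_i-x_j\|^2$ and $D=t^{-1}\sum_{s=1}^tD_s$. Stationarity of $(\pi_i)$ gives $D_t\leq2D_s+2D_{t-s}$. Averaging over $1\leq s\leq t$, one obtains $D_t\leq4D$.

Apply Theorem \ref{t4.2} with $N=t$, $V_k=\{k\}\times\{1,\dots,n\}$, transition matrix $A$, and $x(t,i)=x_i$. Use \eqref{4.5} at $v=(k,i)$ with $z=x_i$, and average against $\pi_i$. Writing $y_k(i)=y(k,i)$, one finds
\[
\sum_i\pi_i\|y_k(i)-x_i\|^2\leq C_0D_{t-k},\quad
\sum_{k=0}^{t-1}\sum_{i,j}\pi_ia_{ij}\|y_{k+1}(j)-y_k(i)\|^2\leq C_0D_t.
\]
Let $z_i=t^{-1}\sum_{k=0}^{t-1}y_k(i)$. By convexity, $\sum_i\pi_i\|z_i-x_i\|^2\leq C_0D$. Moreover,
\[
z_j-z_i=\frac1t\sum_{k=0}^{t-1}\big(y_{k+1}(j)-y_k(i)\big)+\frac1t\big(y_0(j)-x_j\big).
\]
Consequently, $t\sum_{i,j}\pi_ia_{ij}\|z_j-z_i\|^2\leq2C_0D_t+2C_0D_t/t\leq16C_0D$.
\end{proof}

The Markov type $2$ constant $M_2(\cM)$ of a metric space $(\cM,d_\cM)$ is the least $M\in[0,\infty]$ such that
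\[
\sum_{i,j}\pi_i(A^t)_{ij}\,d_\cM(u_i,u_j)^2\leq M^2\,t\sum_{i,j}\pi_ia_{ij}\,d_\cM(u_i,u_j)^2
\]
for all $n$, $t$, $A$, $(\pi_i)$ as in \eqref{1.1} and all $u_1,\dots,u_n\in\cM$. It equals $1$ for Hilbert spaces \cite{Ba92} and is $O(\sqrt p)$ for $L^p$, $2\leq p<\infty$ \cite{NPSS06}. We use Ball's extension theorem in the following form.

\begin{theorem}[{\cite[Theorem~1.11]{MN13}}]\label{t5.2}
Let $\cY$ be a Banach space in which \eqref{1.1} holds with constant $C$. Suppose that $M_2(\cM)<\infty$, that $S\subseteq\cM$, and that $f\colon S\to\cY$ is Lipschitz. Then for every finite $T\subseteq\cM$ there is a map $F_T\colon T\to\cY$ which agrees with $f$ on $S\cap T$ and satisfies $\|F_T\|_{\Lip}\leq C_1C^{1/2}M_2(\cM)\|f\|_{\Lip}$, where $C_1$ is absolute.
\end{theorem}

\begin{corollary}\label{c5.3}
Suppose that $M_2(\cM)<\infty$ and $\emptyset\neq S\subseteq\cM$. Then every Lipschitz map $f\colon S\to L^1/H^1_0$ has an extension $F\colon\cM\to L^1/H^1_0$ with
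\[
\|F\|_{\Lip}\leq C_1(17C_0)^{1/2}M_2(\cM)\|f\|_{\Lip}.
\]
\end{corollary}

\begin{proof}
Let $A(\bbD)$ be the disc algebra and $M_s$ the space of singular measures on $\bbT$. By the F.\ and M.\ Riesz theorem,
\begin{equation}\label{5.1}
A(\bbD)^*=\cX\oplus_1M_s.
\end{equation}
Consider the maps $F_T$ given by Theorems \ref{t5.1} and \ref{t5.2}, for finite sets $T$ containing a fixed point of $S$. For each $u\in\cM$, the values $F_T(u)$ with $T\ni u$ are bounded. Take their weak$^*$ limit in $A(\bbD)^*$ along an ultrafilter refining the order filter of these sets. The limit map extends $f$ and has the stated Lipschitz bound. Composing it with the contractive projection onto $\cX$ in \eqref{5.1} gives $F$.
\end{proof}

We turn to the second result.

\begin{theorem}\label{t5.4}
For $n\in\bbN$, $m\in4\bbN$, and $f\colon\bbZ_m^n\to L^1/H^1_0$, inequality \eqref{1.2} holds with $C=24C_0$.
\end{theorem}

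\begin{proof}
Let $\cE=\bbE_{u,\varepsilon}\|f(u+\varepsilon)-f(u)\|^2$. For $0\leq k\leq n$ one has $2\sum_{l>k}\varepsilon_le_l=\varepsilon+\varepsilon'$, where $\varepsilon'$ arises from $\varepsilon$ by changing the signs of the first $k$ coordinates. Since $\varepsilon'$ and $\varepsilon$ have the same distribution,
\[
\bbE_{u,\varepsilon}\Big\|f\Big(u+2\sum_{l>k}\varepsilon_le_l\Big)-f(u)\Big\|^2\leq4\cE.
\]
Apply Theorem \ref{t4.2} with $N=n$, $V_k=\{k\}\times\bbZ_m^n$, and $x(n,u)=f(u)$, to the chain whose $k$th step adds $2\varepsilon_ke_k$. Use \eqref{4.5} at $v=(k,u)$ with $z=f(u)$, and average over $u$. With $y_k=y(k,\cdot)$, this gives
\[
\bbE_u\|y_k(u)-f(u)\|^2\leq4C_0\cE,\quad
\sum_{k=1}^n\bbE_{u,\varepsilon}\|y_k(u+2\varepsilon_ke_k)-y_{k-1}(u)\|^2\leq4C_0\cE.
\]
The values $\varepsilon_k=0$ and $\varepsilon_k=1$ each have probability $1/3$. Hence the numbers $\delta_k=\bbE_u\|y_k(u+2e_k)-y_k(u)\|^2$ satisfy $\sum_k\delta_k\leq24C_0\cE$.

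Now replace $f$ by $y_k$ at the points $u$ and $u+\frac m2e_k$, and join these points by $m/4$ steps of size $2e_k$. One obtains
\[
\bbE_u\big\|f\big(u+\tfrac m2e_k\big)-f(u)\big\|^2\leq3\big[8C_0\cE+(m/4)^2\delta_k\big].
\]
Summation over $k$ completes the proof.
\end{proof}

The following consequence is obtained by the argument of \cite{MN08}.

\begin{corollary}\label{c5.5}
Neither $c_0$ nor any $\ell^q$, $2<q<\infty$, admits a coarse or a uniform embedding into $L^1/H^1_0$.
\end{corollary}

\begin{proof}
We may take the sequence spaces to be complex, and we put $q=\infty$ for $c_0$. Given a map $\varphi$ from such a space into $\cX$, set
\[
\alpha(t)=\inf_{\|a-a'\|\geq t}\|\varphi(a)-\varphi(a')\|,\quad
\beta(t)=\sup_{\|a-a'\|\leq t}\|\varphi(a)-\varphi(a')\|.
\]
Choose $m\in4\bbN$ with $\sqrt n\leq m\leq5\sqrt n$, and let $s>0$. Theorem \ref{t5.4}, applied to $f(u)=\varphi\big(s\sum_k\exp(2\pi iu_k/m)\,e_k\big)$, yields
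\[
\alpha(2s)\leq25\,C_0^{1/2}\,\beta\big(2\pi s\,n^{1/q-1/2}\big).
\]
A uniform embedding has $\alpha(2)>0$ and $\beta(0+)=0$. This is excluded by taking $s=1$ and $n\to\infty$. A coarse embedding has $\beta(2\pi)<\infty$ and $\alpha(t)\to\infty$ as $t\to\infty$. This is excluded by taking $s=n^{1/2-1/q}$.
\end{proof}

\begin{remark}\label{r5.6}
Bourgain's theorem was not used above. Since metric cotype $2$ implies cotype $2$ for Banach spaces \cite[Theorem~1.2]{MN08}, it is contained in Theorem \ref{t5.4}. \hfill$\diamond$
\end{remark}

\appendix
\section{The Duals of the Disc Algebra and of $H^\infty$}\label{sA}

The preceding results carry over to two larger spaces by standard arguments.

\begin{proposition}\label{pA.1}
With different absolute constants, Theorems \ref{t4.2}, \ref{t5.1}, and \ref{t5.4} and Corollaries \ref{c5.3} and \ref{c5.5} hold for $A(\bbD)^*$ and for $(H^\infty)^*$ in place of $L^1/H^1_0$.
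\end{proposition}

\begin{proof}
It suffices to prove Theorem \ref{t4.2}. The deductions in Section \ref{s5} then apply, and for a dual space no projection is needed in Corollary \ref{c5.3}. Moreover, it is enough to verify \eqref{4.5} for $z=c(v)$, because
\[
\|c(v)-z\|^2\leq\bbE_v\|\xi-z\|^2,\quad\bbE_v\|\xi-c(v)\|^2\leq4\,\bbE_v\|\xi-z\|^2.
\]

Let $\lambda$ be a finite measure. Lemma \ref{l2.1} holds for the algebra $L^\infty(\lambda)$ in place of $H^\infty$, with $b_\omega=g_\omega$. Hence Sections \ref{s3} and \ref{s4} apply without change to $L^1(\lambda)$. Every finite subset of $M_s$ lies in a subspace of this form, so \eqref{4.5} holds for $M_s$. Treating the two summands in \eqref{5.1} separately proves it for $A(\bbD)^*$.

Finally, let $x$ take values in $(H^\infty)^*=\cX^{**}$, and let $E$ be the span of its range. The principle of local reflexivity gives a net of linear maps $T_\alpha\colon E\to\cX$ with $\|T_\alpha\|\leq2$ and $T_\alpha h\to h$ weak$^*$ for all $h\in E$. Theorem \ref{t4.2} provides uniformly bounded extensions $y_\alpha$ of $T_\alpha x$. Let $y$ be a weak$^*$ cluster point of this net. Then $y$ extends $x$, and by weak$^*$ lower semicontinuity of the norm it satisfies \eqref{4.5} for $z=c(v)$ with constant $4C_0$.
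\end{proof}

\end{document}
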